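# Arnold diffusion on sets of measure $\sqrt\varepsilon$ for generic nearly integrable convex systems on $\mathbb A^n$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider systems $h(r)+\varepsilon f(\theta,r)$ on $\mathbb A^n=\mathbb T^n\times\mathbb R^n$, $n\ge3$, with $h$ smooth and strictly convex. A point of an energy level is called diffusing if its orbit visits each member of a prescribed finite family of open sets. KAM theory bounds the measure of the diffusing points by $O(\sqrt\varepsilon)$. We prove that this bound is attained.

Theorem I states that, for every $f$ and every small $\varepsilon$, a change of $f$ of arbitrarily small prescribed $C^\kappa$ size produces a diffusing set of measure at least $c\sqrt\varepsilon$. Theorem II states that for a generic $f$ in $C^\kappa$, $2\le\kappa\le\infty$, along a sequence $\varepsilon\to0$, a set of measure $\varepsilon^{1/2+o(1)}$ consists of orbits which are asymptotically dense in the whole energy level.

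We first construct a thin channel from the open sets to an isochronous resonant well. We then show that a fixed proportion of the well can be made to pass through the channel, however thin it is.

# Introduction and main results

## 1. The general setting

**1.** Arnold [A64, A94] conjectured that a typical small perturbation of an integrable system with at least three degrees of freedom has orbits joining any two regions of a connected energy level. For convex systems, Mather [Mat] formulated this as a cusp-generic statement. With three degrees of freedom it was treated by Cheng [C], by Kaloshin and Zhang [KZ], and by Marco [Mar] and Gidea and Marco [GM] through chains of normally hyperbolic cylinders. Higher dimensions are treated in [BKZ, CX].

**2.** These theorems do not say *how many* orbits diffuse. The diffusing set is open, but the proofs give no lower bound for its measure. The upper bound given by KAM theory is $O(\sqrt\varepsilon)$, which is the volume of a simple resonance zone.

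There are reasons to expect much less. Resonance zones contain many secondary tori [MNT]. Arnold, Kozlov and Neishtadt [AKN] conjectured that, for general analytic systems, the set free of tori has measure of order $\varepsilon$. Biasco and Chierchia [BC] proved the corresponding upper bound, up to a logarithm, for generic analytic mechanical systems.

The lower bounds we know of concern special systems. Marco and Sauzin [MS] constructed Gevrey maps with wandering domains, whose measure is exponentially small [LMS]. Capiński and Gidea [CG] obtained explicit estimates in a restricted three-body problem. The orbits of Guardia and Kaloshin [GK] have a large closure, which is a different property.

**3.** Throughout the paper $n\ge3$ and $\mathbb T=\mathbb R/\mathbb Z$. The function $h\in C^\infty(\mathbb R^n)$ is superlinear with positive definite Hessian, $\omega=\nabla h$, and $e>\min h$. We fix a closed ball $B$ containing $h^{-1}(e)$ in its interior and set $C^\kappa=C^\kappa(\mathbb T^n\times B)$.

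For $H$ close to $h$ in $C^2$, the level $H^{-1}(e)$ is compact and regular. We write $\operatorname{vol}$ for its Liouville measure.

## 2. Diffusing sets and Theorems I and II

**1.** Let $\mathcal O=(O_i)$ be a finite family of open subsets of $\mathbb A^n$, each meeting $\mathbb T^n\times h^{-1}(e)$. The *diffusing set* is
$$\mathcal D(H,\mathcal O)=\{z\in H^{-1}(e)\mid \text{the orbit of } z \text{ meets every } O_i\}.$$
By Poincaré recurrence, almost every orbit in this set visits each $O_i$ infinitely often, and so visits them in any prescribed order.

**Theorem I (Diffusion on sets of measure $\sqrt\varepsilon$).** *Let $2\le\kappa<\infty$, $f\in C^\kappa$ and $\eta>0$, and fix $\mathcal O$. There exist $c>0$ and $\varepsilon_0>0$ such that, for every $\varepsilon\in(0,\varepsilon_0)$, there is $\tilde f\in C^\infty$ with $\|\tilde f-f\|_{C^\kappa}<\eta$ and*
$$\operatorname{vol}\mathcal D(h+\varepsilon\tilde f,\mathcal O)>c\sqrt\varepsilon .$$
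*This inequality persists in a $C^2$ neighborhood of $\tilde f$.*

**Theorem II (Generic perturbations).** *Let $2\le\kappa\le\infty$, and let $\varpi(\varepsilon)>0$ be any function tending to $0$ with $\varepsilon$. For every $f$ in a residual subset of $C^\kappa$ there is a sequence $\varepsilon_j\to0$ with the following property. The set of points whose orbit under $h+\varepsilon_jf$ is $1/j$-dense in the level of energy $e$ has measure at least $\varpi(\varepsilon_j)\sqrt{\varepsilon_j}$.*

**2.** The KAM bound, recalled in the Appendix, shows that the exponent is optimal.

**Corollary.** *Let $2n<\kappa\le\infty$. For $f$ in a residual subset of $C^\kappa$, and for every $\mathcal O$ containing two sets whose projections in action have disjoint closures,*
$$\liminf_{\varepsilon\to0}\frac{\log\operatorname{vol}\mathcal D(h+\varepsilon f,\mathcal O)}{\log\varepsilon}=\frac12 .$$

Thus, for generic smooth perturbations, neither secondary tori nor any other mechanism can improve the KAM bound on the measure of the unstable orbits.

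**3.** For a fixed $f$, Theorem II concerns a sequence of values of $\varepsilon$, so it does not replace the cusp-generic existence theorems. We give no estimate of the diffusion time and no statement in the analytic topology. No earlier diffusion theorem is used in the proofs.

## 3. Outline of the proofs

- One averaging step makes the system exactly integrable near a broken line joining the open sets. At the end of the line we dig a potential well of depth of order $\varepsilon$. Its core is isochronous, has integer period, and has volume of order $\sqrt\varepsilon$. From then on $\varepsilon$ is fixed and all further perturbations are arbitrarily small.

- Let $U$ be the set of points whose past orbit has visited the open sets. We propagate $U$ along the line. Near a separatrix, a small kick combined with the unbounded twist moves the actions to any nearby prescribed value. A planar intermediate value argument passes from one resonance to the next. The same tools bring $U$ into the core of the well.

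- The core is at rest in a rotating frame. We let it flow very slowly through a thin stream which meets $U$. A tiny but fixed fraction of the stream lies in $U$. Part of the rest leaves the well, and we have no control over it until it returns.

- We insert random delays in the stream. Whatever happens outside, successive returns become almost independent trials. For some choice of the delays, half of the stream belongs to orbits which meet $U$.

The propagation of $U$ is a form of Arnold's mechanism [A64]. It is close to the use of separatrix maps by Treschev [T], of scattering maps by Gidea, de la Llave and Seara [GLS], and of successive small perturbations by Douady [D]. The slow stream is related to Herman's synchronized periodic orbits, as used in [MS, LMS]. The collision estimate in Section 8 is of the kind used by Luby and Rackoff [LR].

**Structure of the paper.** Part I constructs the channel up to the edge of the well. Part II enters the well, proves the measure estimate and deduces the theorems.

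# Part I. From the open sets to a resonant well

## 4. Gates and steering

**1. Conventions.** The Hamiltonians in Sections 4 to 8 are $C^\infty$. Unparametrized orbits depend only on the energy hypersurface, so we may multiply $H-e$ by a positive function. A perturbation is *small* if its $C^\kappa$ norm can be taken as small as we wish, all earlier choices being fixed. *Strictly convex* refers to a definite Hessian or second fundamental form. The letter $\chi$ denotes various cutoff functions.

Given finitely many open sets, let $U=U(H)$ be the set of points whose negative semiorbit meets each of them. This set is open and positively invariant. Continuous dependence gives the following property.

**(P)** If a compact set lies in $U(H)$, a fixed neighborhood of it lies in $U(H')$ for all $H'$ close to $H$ in $C^2$.

We will add finitely many perturbations in succession. Each one will vanish at the last point known to lie in $U$, and will be small enough for that point to remain in $U$.

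**2. Kicks.** Let $\Sigma$ be a transverse section in $H^{-1}(e)$ and let $L\in C_c^\infty(\Sigma)$. Take symplectic flow-box coordinates $(t,E,z)$ with $H=E$ and $\Sigma=\{t=0,\ E=e\}$. Add to $H$ the function
$$\nu\, b(t)\chi(E)L(z),$$
where $\chi=1$ near $e$, and $b$ has integral $1$ and is supported in a short interval of negative times.

An orbit which used to reach $\Sigma$ at $z$ now reaches it at the image of $z$ under the time-$\nu$ flow of $L$. We call this a *kick* of amplitude $\nu$, and we call its support a *box*. The box can be as thin as we wish. Points of $\Sigma$ are always taken after the kick.

**3. Gates.** A *gate* is a piece $C\times\Delta$ of a section, with symplectic coordinates $(\varphi,I)$, where $C$ is an open cube and $\Delta\subset\mathbb R^{n-1}$ is open.

We say that a point $z$ *spreads over* $I^0\in\Delta$ if the following holds. For every neighborhood $\mathcal V$ of $z$ and every continuous $\beta:\Delta\to C$, there are values $I$ arbitrarily close to $I^0$ such that some orbit issued from $\mathcal V$ first hits the gate at $(\beta(I),I)$.

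**Lemma 4.1 (Steering).** *Let $K\subset\Delta$ be compact and connected, and let $K^*$ be dense in $K$. Assume that, for $I\in K^*$, every point of $C\times\{I\}$ spreads over $I$. Assume also that some $z\in U$ spreads over a point of $K$. Then, after a small kick at the gate, $U$ meets $C\times\{I^1\}$ for every $I^1$ in a neighborhood of $K$.*

*Proof.* Let $\varphi_*$ be the center of $C$. Choose $L$ supported in the gate, with $L=\frac12|\varphi-\varphi_*|^2$ for $|\varphi-\varphi_*|\le\delta$ and $I$ near $K$. There the kick reads
$$(\varphi,I)\mapsto(\varphi,\ I-\nu(\varphi-\varphi_*)).$$
Suppose that a point of $U$ spreads over $I^0\in K$, and let $|I^1-I^0|<\nu\delta/2$. Take $\beta(I)=\varphi_*+(I-I^1)/\nu$ near $I^0$. The orbit given by the definition meets the box only at its end, where the kick sends it to $(\beta(I),I^1)$. Hence $U$ meets $C\times\{I^1\}$.

If $I^1\in K^*$, the argument can be repeated. Since $K$ is connected and $K^*$ is dense, we reach every point within distance $\nu\delta/2$ of $K^*$. ∎

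**Lemma 4.2.** *Let $Z\subset\mathbb R^{n-1}$ be a hypersurface through $I^0$, and let $\tau$ be a continuous $\mathbb R^{n-1}$-valued map defined on one side of $Z$ near $I^0$. Assume that*
$$|\tau(I)|\to\infty,\qquad \tau(I)/|\tau(I)|\to w(I')\qquad\text{as } I\to I'\in Z,$$
*where $w:Z\to S^{n-2}$ is a local diffeomorphism. Then, for every lattice $\Lambda$ and every bounded continuous $\beta$, there are points $I$ arbitrarily close to $I^0$ with $\tau(I)-\beta(I)\in\Lambda$.*

*Proof.* The map $\tau-\beta$ satisfies the same assumptions, so take $\beta=0$. After a rotation, $w(I^0)=(1,0,\dots,0)$. Write $\tau=(\tau_1,\tau')$. Choose coordinates $(v,t)$ near $I^0$ such that $\tau$ is defined for $t>0$, and $w$ is parallel to $(1,v)$ on $Z=\{t=0\}$.

Fix a small $\delta$. For $t_1$ small, we have $\tau_1>0$ and $|\tau'/\tau_1-v|<\delta/2$ on $[-\delta,\delta]^{n-2}\times(0,t_1]$. Choose $(\lambda_1,\lambda')\in\Lambda$ with $|\lambda'/\lambda_1|<\delta/2$ and with $\lambda_1>\tau_1$ on $\{t=t_1\}$. Then choose $t_0<t_1$ with $\tau_1>\lambda_1$ on $\{t=t_0\}$.

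By the Poincaré–Miranda theorem, the map $(\tau'/\tau_1-\lambda'/\lambda_1,\ \tau_1-\lambda_1)$ has a zero in $[-\delta,\delta]^{n-2}\times[t_0,t_1]$. ∎

We use this lemma as follows. Suppose that, in some angle-action coordinates, the passage from a section through $z$ to the section carrying the gate reads
$$(\varphi,I)\mapsto(\varphi+\tau(I),I),$$
with $\tau$ as in the lemma. Suppose also that, on the gate, these actions are a diffeomorphic function of the actions of the gate. Then $z$ spreads.

The passage will always be computed for an integrable Hamiltonian. We then check that the passages *which end in the gate* avoid the supports of the remaining perturbations.

**4. Pendulums.** Consider a Hamiltonian $H(x,y,I)$ with $\partial_y^2H>0$. Here $x\in\mathbb T$ is conjugate to $y$, and the angles $\varphi$ conjugate to $I$ are cyclic. Set
$$F(x,I)=\min_yH,\qquad M(I)=\max_xF,\qquad Z=\{M=e\}.$$
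Assume that $M$ is smooth with $\nabla M\neq0$. We call $\{M<e\}$ the *rotating side* of $Z$ and $\{M>e\}$ the *trapped side*.

**Lemma 4.3.** *Consider orbit segments between two sections $\{x=\mathrm{const}\}$, depending continuously on $I$ on one side of $Z$. Assume that they pass at most twice above each $x$, and that they pass over, or turn back near, a maximum point of $F$. Then the increment $\tau$ of $\varphi$ satisfies $|\tau|\to\infty$ and $\tau/|\tau|\to\nabla M/|\nabla M|$ on $Z$.*

*Proof.* We have $\tau=\int\partial_IH\,dt$. As $I\to I'\in Z$, the duration tends to infinity, because the limit orbit converges to an equilibrium of the $(x,y)$ system. The time spent away from the maximum points of $F(\cdot,I')$ stays bounded, since $|\dot x|$ is bounded below there. At the equilibria above these maximum points, $\partial_IH=\partial_IF=\nabla M(I')$. ∎

So Lemma 4.2 applies wherever the Gauss map of $Z$ is a local diffeomorphism. This is the case when $Z$ is strictly convex.

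**Lemma 4.4.** *Assume that the levels of $H(x,y,I)$ are fiberwise strictly convex. On a family of rotating tori $y=Y(x,H,I)$, with $\partial_yH\neq0$, there are angle-action coordinates $(\tilde\theta,\tilde r)$ with the following properties.*

- *The actions $I$ are unchanged, and the angles are unchanged on a given section $\{x=x_0\}$.*
- *The change of coordinates is the identity where $H$ does not depend on $x$.*
- *We have $H=\tilde h(\tilde r)$, and the levels of $\tilde h$ are strictly convex.*
- *At fixed energy, the translation $\tau$ of the first return map to $\{x=x_0\}$ is the gradient of a strictly convex function of $I$.*

*Proof.* Set $\tilde y=\int_{\mathbb T}Y\,dx$ and use the generating function $x_0\tilde y+\int_{x_0}^xY\,dx'+\varphi\cdot I$. At fixed energy, $D_I^2Y$ is definite, with sign opposite to that of $\partial_yH$. The same is therefore true of $D^2_I\tilde y$. Finally $\tau=-\operatorname{sgn}(\partial_yH)\nabla_I\tilde y$. ∎

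## 5. The prepared Hamiltonian

In this section we reduce Theorem I to a convenient model. We freely divide $\eta$ by constants.

**1. Open sets of actions.** Choose $(\theta,r)\in O_i$ with $h(r)=e$ and $\omega(r)$ nonresonant. Every unperturbed orbit on $\mathbb T^n\times\{r\}$ meets $O_i$ within a fixed time. So there is a ball $O_i'$ around $r$ such that, for $H$ close to $h$, every orbit meeting $\mathbb T^n\times O_i'$ meets $O_i$. It suffices to treat the sets $\mathbb T^n\times O_i'$.

**2. The broken line.** By density, assume that $f$ is a trigonometric polynomial with smooth coefficients $f_k(r)$. Identify $h^{-1}(e)$ with $S^{n-1}$ through $\omega/|\omega|$. Choose a simple spherical polygonal line $\Gamma$ whose vertices $r^0,\dots,r^{j_*}$ are rational directions, such that:

- each $O_i'$ contains a vertex;
- $\Gamma$ meets the resonance hyperplanes of the nonzero modes of $f$ only at interior vertices, transversally and one at a time.

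To obtain it, take a generic line with rational vertices and add the crossing points to the vertices.

Attach to $r^j$ a primitive vector $k_j\perp\omega(r^j)$. If $r^j$ is a crossing point, $k_j$ defines the hyperplane crossed. Otherwise choose $k_j$ so that $k_j^\perp$ is transverse to the adjacent edges, and separates them when there are two.

**3. Averaging.** Let $\chi_j$ be cutoffs with small disjoint supports, equal to $1$ near $r^j$. Let $\chi^k$ be the sum of those $\chi_j$ for which $k_j$ is parallel to $k$. The function
$$S=\sum_{k\ne0}\frac{(1-\chi^k)f_k}{2\pi i\,k\cdot\omega}\,e^{2\pi ik\cdot\theta}$$
is smooth near $\mathbb T^n\times\Gamma$, and we cut it off outside a neighborhood of this set. Its time-$\varepsilon$ map conjugates $h+\varepsilon f$ to
$$h+\varepsilon(f-\omega\cdot\partial_\theta S)+O(\varepsilon^2).$$

The conjugacy is $O(\varepsilon)$-close to the identity in every $C^\kappa$ norm. Removing the remainder changes $f$ by $O(\varepsilon)$. After one further small change of $f$, independent of $\varepsilon$, we may therefore assume that near $\mathbb T^n\times\Gamma$
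$$f=f_0(r)+\sum_{j<j_*}\chi_j(r)f^j(k_j\cdot\theta,r),$$
where each $f^j(\cdot,r^j)$ has a unique maximum, which is nondegenerate.

**4. The well.** Near $r^{j_*}$, use unimodular coordinates $(\theta_0,\varphi,x;I_0,p,y)$ with $x=k_{j_*}\cdot\theta$ and $\partial_{I_0}h>0$. Here $\varphi\in\mathbb T^{n-2}$. Solving for $I_0$ and applying the Morse lemma in $y$, we get
$$h+\varepsilon f_0-e=\lambda(r)\Big(I_0+g(p)+\tfrac12u^2\Big),$$
with $\lambda>0$, $D^2g>0$, $u=u(p,y)$ and $\partial_yu>0$. All these functions are smooth, uniformly in $\varepsilon$. Set
$$X=x/\partial_yu,\qquad \hat\varphi=\varphi-X\partial_pu .$$
Then $(\theta_0,\hat\varphi,X;I_0,p,u)$ are symplectic coordinates for $|x|<1/2$.

Fix $0<X_0<X_1$ so small that $|X|\le X_1$ implies $|x|<1/2$. Choose a smooth even function $v$, vanishing for $|X|\ge X_1$, with
$$v'=4\pi^2X\ \text{ on }[0,X_0],\qquad 0<v'<4\pi^2X\ \text{ on }(X_0,X_1).$$
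Let $m=\lceil (b\sqrt\varepsilon)^{-1}\rceil$, and define
$$H_0=h+\varepsilon f+m^{-2}\chi(r)\lambda(r)v(X),$$
where $\chi=1$ near $r^{j_*}$. The constant $b>0$ is independent of $\varepsilon$, and so small that the added term has norm less than $\eta\varepsilon$.

Let $\bar p$ be the $p$-component of $r^{j_*}$. There is $b_0>0$, independent of $\varepsilon$, such that for $|p-\bar p|<6b_0$ and $u$ near $0$ the level is given by
$$I_0+g(p)+P=0,\qquad P=\tfrac12u^2+m^{-2}v(X).\tag{5.1}$$

The *well* is the set $\{P<0\}$. Orbits of $P$ with amplitude at most $X_0$ have period exactly $m$, and they fill a disc of area
$$J_*=2\pi^2X_0^2/m.\tag{5.2}$$
By comparison with the harmonic oscillator, the other orbits in the well have period larger than $m$. The period tends to infinity as $P\to0^-$.

**5. Vertices.** Near $r^j$, take unimodular coordinates $(x,\varphi;y,I)$ with $x=k_j\cdot\theta$. For small $\varepsilon$, $H_0$ is a pendulum. Its function $M$ is smooth, strictly convex and $O(\varepsilon)$-close to $\min_yh$. Write $Z_j=\{M=e\}$. For $j<j_*$, the maximum of $F(\cdot,I)$ is unique and nondegenerate.

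Choose $x_j$ away from the maximum points of $F$, with $x_{j_*}=0$. Near $Z_j$, the set $\{x=x_j\}$ meets the level in two sections, distinguished by the sign of $\dot x$. We call them $\Sigma_j^{\rm in}$ and $\Sigma_j^{\rm out}$, according to the sign of $k_j\cdot\omega$ on the incoming and outgoing edges. Changing the sign of $k_{j_*}$ if necessary, we have $\Sigma^{\rm in}_{j_*}=\{X=0,\ u>0\}$.

**6. Edges.** Fix an edge. The coordinates of Lemma 4.4 at its two ends are the identity in between. They therefore form one system $(\tilde\theta,\tilde r)$ along the edge, in which $H_0=\tilde h(\tilde r)$. Choose a primitive $l\in\mathbb Z^n$ orthogonal to the rational plane of the edge, and set
$$\xi=l\cdot\tilde\theta,\qquad R=\{\tilde h=e,\ l\cdot\nabla\tilde h=0\}.$$

At either end, write $l\cdot\theta=l_0x+l'\cdot\varphi$. We have $l'\ne0$, since $l$ is not parallel to $k_j$. A *chord* is a nontrivial segment
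$$\{I+sl'\mid s_-\le s\le s_+\}$$
cut out by $\{M\le e\}$ on a line of direction $l'$. Above a chord, the first return map to the section acts by
$$(\xi,s)\mapsto(\xi+\rho(s),s),\qquad s_-<s<s_+.\tag{5.3}$$
By Lemmas 4.3 and 4.4, $\rho$ increases strictly from $-\infty$ to $+\infty$. It has the sign of $l\cdot\nabla\tilde h$, so its unique zero is a point of $R$. We call it the resonant point of the chord.

**Lemma 5.1.** *For small $\varepsilon$, the set $R$ contains arcs which join the resonant points of arbitrarily short chords at the two ends of the edge. These chords shrink to points of $Z_{j-1}$ and $Z_j$ lying in prescribed neighborhoods of the vertices. The arcs attached to different edges lie on disjoint sets of tori.*

*Proof.* At a fixed distance from the vertices, $\tilde h$ is $O(\varepsilon)$-close to $h$ in $C^2$. The implicit function theorem gives an arc of $R$ close to that part of the edge.

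At a vertex we have $\nabla M\neq0$ and $l'\cdot\nabla M=O(\varepsilon)$. So nearby lines of direction $l'$ meet $\{M\le e\}$ only near the vertex. The minimum of $M$ on such a line is a smooth function of the line, with nonzero differential.

The end of our arc is the resonant point of one of these chords. Move the line so that the minimum of $M$ increases to $e$, and follow the resonant point. The last assertion holds because $\Gamma$ is simple and $\dot x$ has opposite signs on the two edges at a vertex. ∎

**From now on $\varepsilon$ is fixed, and all further perturbations are small.**

## 6. Crossing an edge

Let $U_j$ be the set $U$ associated with those sets $\mathbb T^n\times O_i'$ for which $O_i'$ contains one of $r^0,\dots,r^j$. Every point of $\Sigma_0^{\rm in}$ above $Z_0$, near $r^0$, belongs to $U_0$.

**Proposition 6.1.** *Assume that $U_{j-1}$ contains a point of $\Sigma^{\rm in}_{j-1}$ above $Z_{j-1}$. After a small perturbation, $U_j$ contains a point of $\Sigma^{\rm in}_j$ above $Z_j$.*

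*The perturbation is supported in thin boxes in front of $\Sigma^{\rm out}_{j-1}$ and $\Sigma^{\rm in}_j$, and in a compact union of rotating tori of the $j$-th edge.*

The proposition is applied inductively, so the supports of the earlier perturbations are of the kind described in it.

*Proof.* Fix two smooth even functions $V$ and $A$ on $\mathbb T$ such that:

- $V$ vanishes for $0.2\le|\xi|\le0.5$. Its maximum is $1$ and is reached exactly at $\pm0.1$, nondegenerately.
- $A$ is supported in $0.3\le|\xi|\le0.4$. The odd function $\gamma=-A'$ is nonnegative on $[0.3,0.35]$, and $\gamma(0.35)=1$.

Put on $\Sigma^{\rm out}_{j-1}$ and on $\Sigma^{\rm in}_j$ a kick of amplitude $\alpha$ generated by $\chi(I)A(\xi)$. Here $\chi$ is supported near the limit point of the chords and equals $1$ near that point. We call these kicks *ejectors*. Above a short chord they act by
$$(\xi,s)\mapsto(\xi,\ s+\alpha\gamma(\xi)).$$

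Next choose an arc as in Lemma 5.1 whose two chords satisfy $s_+-s_-<\alpha$. Add the term
$$\zeta\,\chi(\tilde r)V(\xi),$$
where $\chi=1$ near the arc and $\chi$ is supported where $|l\cdot\nabla\tilde h|<0.01$. All boxes in front of the two sections will have time thickness less than $1$ and will lie above $|\xi|\ge0.3$. They are therefore disjoint from the support of this term.

For small $\zeta$, the Hamiltonian near the arc is a pendulum in the angle $\xi$, with saddles at $\xi=\pm0.1$. Its hypersurface $Z$ is the boundary of the projection of $\{\tilde h\le e-\zeta\}$ along $l$, and so it is strictly convex.

At either end, this pendulum and the ejector both preserve $I$ modulo $l'$. Above the chosen chord, the upper separatrix of the pendulum crosses the region $0.2\le|\xi|\le0.5$ at a value $s=s_*$. For small $\zeta$ we have $0<\rho(s_*)<0.01$.

**First step: steering at the vertex.** Put on $\Sigma^{\rm out}_{j-1}$ a gate whose cube lies in $|\xi-\frac12|<0.05$. The given point spreads to this gate through the trapped side of $Z_{j-1}$, by orbits which turn back once. Points of the gate above $Z_{j-1}$ spread through the rotating side, by their first return.

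These passages have actions arbitrarily close to $Z_{j-1}$ and end in the gate. So they avoid the ejectors and the perturbations supported on rotating tori. By Lemmas 4.1–4.3, after a small kick $U_{j-1}$ contains a point of the gate above the end $s_+$ of the chord.

**Second step: reaching the separatrix of the edge.** The set $U_{j-1}$ contains the points with the same angles and with $s<s_+$ close to $s_+$. Since $\rho(s)\to\infty$, their first returns contain a continuous family
$$\xi_0=t,\qquad s_0=\hat s(t)+\alpha\gamma(t),\qquad t\in[-0.35,-0.3],$$
with $s_*<\hat s(t)<s_+$.

Let $\hat\gamma\le0$ be the function on $[-0.35,\infty)$ which equals $\gamma$ on $[-0.35,-0.3]$ and vanishes further to the right. Consider the auxiliary recursion
$$\xi_{i+1}=\xi_i+\rho(\max(s_i,s_*)),\qquad s_{i+1}=s_i+\alpha\hat\gamma(\xi_{i+1}).$$
The sequence $s_i$ is nonincreasing, and $\xi_i$ increases by at least $\rho(s_*)$ at each step. Hence $s_i$ is constant after a bounded number of steps, and its final value $s_\infty(t)$ is continuous in $t$. We have
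$$s_\infty(-0.3)>s_*,\qquad s_\infty(-0.35)<s_+-\alpha<s_*.$$
So $s_\infty(t)=s_*$ for some $t$.

For this $t$, let $i$ be the first index with $s_i=s_*$. Then $\xi_i\in[-0.35,-0.3)$, and up to this index the recursion is the true dynamics. Afterwards the orbit advances by steps $\rho(s_*)$ and is not kicked again. Thus $U_{j-1}$ contains a point of the upper separatrix with $\xi=-1/4$.

**Third step: steering along the edge.** Put a gate on $\{\xi=0,\ \dot\xi>0\}$. The point just found spreads to it through the rotating side, by passing over the saddle at $-0.1$. Points of the gate above $Z$ spread through the trapped side, by oscillating between the two saddles.

All these passages stay in $|\xi|\le1/4$ and meet no earlier box. Apply Lemma 4.1 to an arc $K\subset Z$ joining the points which correspond to the two chords. We obtain a point $z_0\in U_{j-1}$ of the gate, on the upper separatrix, corresponding to the chord at $r^j$.

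**Fourth step: leaving the edge.** Take a path $z_t$, $0\le t\le1$, in $U_{j-1}$ and in the gate, corresponding to the same chord and lying above the separatrix for $t>0$. Let $(\xi_i(t),s_i(t))$ be the successive points of the orbit of $z_t$ on $\Sigma_j^{\rm in}$, with $\xi$ lifted to $\mathbb R$. Call an index $i$ *critical* if $\xi_i\ge0.35$ or $s_i\ge s_+$.

There is no critical index for $t=0$, since that orbit converges to the saddle at $0.1$. For $t=1$ the orbit passes over this saddle. From $\xi=0.2$ until the first critical index, $s_i$ is nondecreasing and $\rho(s_i)>0$. So a critical index $i_1$ exists for $t=1$.

Let $t_*$ be the infimum of the parameters having a critical index at most $i_1$. Having no such index is an open condition, so $t_*>0$ and $t_*$ has one. Let $i$ be the first. Letting $t$ increase to $t_*$ gives
$$\xi_i(t_*)\le0.35,\qquad s_i(t_*)\le s_+.$$
If $\xi_i(t_*)=0.35$, the ejector gives $s_i(t_*)>s_-+\alpha>s_+$, which is impossible. Hence $s_i(t_*)=s_+$.

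This point of $\Sigma_j^{\rm in}$ lies above $Z_j$ and in $U_{j-1}$. It is close to $\mathbb T^n\times\{r^j\}$, so it lies in $U_j$. ∎

# Part II. The reservoir

We now write $U=U_{j_*}$ and use the Hamiltonian (5.1), for which $\theta_0$ is the time. Set $\vartheta=(\theta_0,\hat\varphi)$, $I=(I_0,p)$ and $B_0=\{|p-\bar p|<b_0\}$.

By Part I, $U$ contains a point with $X=0$, $u>0$, $P=0$ and $p=p^1\in B_0$. The only perturbation made so far which meets the well is the last ejector. We may assume that it is supported where $p\in B_0$ and $|P|$ is as small as we wish. The perturbations below are cut off outside the regions in which we use them.

## 7. Entering the well

**1. The rotating frame.** Let $(\psi,J)$ be angle-action coordinates for $P$ in the well, where $J$ is the enclosed area. From now on $x$ and $y$ denote the variables
$$x=\theta_0-m\psi\in\mathbb T,\qquad y=(J_*-J)/m .$$
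Set
$$q(y)=P(J)-P(J_*)+y,\qquad \hat I_0=I_0-y+P(J_*).$$
Then $I_0+P=\hat I_0+q(y)$, and the symplectic form becomes
$$d\hat I_0\wedge d\theta_0+dp\wedge d\hat\varphi+dy\wedge dx .$$
Since $P'(J)$ is the inverse of the period, $q=0$ for $y\ge0$ and $q'>0$ for $y<0$.

On a section $\{x=\mathrm{const}\}$ we use the angles $t=x+m\psi\in\mathbb R/m\mathbb Z$ and $\hat\varphi$, with conjugate actions $\hat I_0$ and $p$. The angle $t$ is a lift of $\theta_0$.

Let $y_0=J_*/(2m)$. Choose a smooth function $a\ge0$ on $\mathbb T$ which vanishes exactly on $[0.1,0.4]\cup[0.6,0.9]$ and equals $1$ near $0$ and $1/2$. Replace $q$ by
$$Q(x,y)=q(y)+\mu\,\chi(y)\,y\,a(x),$$
where $\mu>0$ is small, and $\chi$ equals $1$ near $[0,y_0]$ and has compact support in the range of $y$.

For $y<0$ we have $\partial_yQ>0$, so the orbits of $Q$ are closed graphs over the $x$ circle. Their period $T(Q)$ tends to infinity as $Q\to0^-$.

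We may assume that $T'\neq0$ on a dense set of these orbits. Indeed, enumerate a dense sequence of them and add successively bump functions of $Q$ with rapidly decreasing norms. The $i$-th one makes $T'\ne0$ on the $i$-th orbit and preserves the earlier inequalities. Their sum is flat on $\{y=0\}$ and on the boundary of the well. Near that boundary the modified $P$ is still an increasing function of $J$ with period tending to infinity. We keep the notation $P$, $Q$, $T$.

**2. An auxiliary resonance.** Choose $p'=p^1-s\mathbf e_1$, with $3b_0<s<4b_0$, such that $\partial_1g(p')$ is rational. Let $l=(l_0,l_1,0,\dots,0)\in\mathbb Z^{n-1}$ be primitive, with $l_1>0$ and $l_0+l_1\partial_1g(p')=0$.

Set $\xi=l\cdot\vartheta+\mathrm{const}$. Choose the constant so that some $\vartheta_*$ with $\xi=1/2$ lies outside the angular support of the last ejector. Replace $I_0+g$ by
$$G=I_0+g(p)+\zeta\chi(p)V(\xi),$$
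where $\chi=1$ near $p'$ and $\chi$ is supported within distance $b_0/2$ of $p'$. Let $\hat G$ be the same expression with $\hat I_0$ in place of $I_0$. The Hamiltonian in the well is now $\hat G+Q$.

For small $\zeta$, the levels of $G$ are fiberwise strictly convex, and $G$ is a pendulum in $\xi$. Its upper separatrix meets $\{V=0\}$ at a point $p_*$ of the segment $[p',p^1]$. The orbits through the points of $(p_*,p^1]$ are rotating.

**Proposition 7.1.** *After three further small kicks, $U$ contains, for every $p\in\overline{B_0}$, a point with $x=y=0$ and with this value of $p$.*

*Proof.* **First step: along the boundary of the well.** Put on $\{X=0,\ u>0\}$ a gate $\mathcal G_1$, with a small cube centered at $\vartheta_*$. Let $K$ be the part of $\{I_0+g(p)=0\}$ above $[p_*,p^1]$, and let $K^*$ be $K$ without the point above $p_*$.

On the side $P<0$, the first return map is the flow of $G$ during one period of $P=-G$. In the coordinates of Lemma 4.4 for $G$, it is the translation by this period times the frequency vector. The period tends to infinity and the levels are strictly convex, so Lemma 4.2 applies. Passages ending in $\mathcal G_1$ avoid the ejector.

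By Lemma 4.1, $U$ contains a point $z'$ of $\mathcal G_1$ with $p=p_*$ and with $P<0$ as close to $0$ as we like. We choose this value of $P$ so that $T'\neq0$ on the corresponding orbit. We also require its period to exceed the time needed by $\xi$ to go from the cube to $\xi=0.7$.

**Second step: across the well.** Put on $\{\xi=0,\ \dot\xi>0\}$ a gate $\mathcal G_2$, whose cube is centered at a point with $x=0$. Its actions are $I$ modulo $l$, and $J$. Take the cube and the box so small that:

- $a=1$ on the box;
- for $y$ near $0$, the angle $\xi$ varies by less than $0.1$ while $x$ crosses the $x$-projection of the box.

In $\{y<0\}$, pass to angle-action coordinates for $Q$ and undo the rotating frame. The Hamiltonian becomes $G+\tilde P(\tilde J)$, with $\tilde P'=(1-1/T)/m$. This is a pendulum in $\xi$. On $\mathcal G_2$ the function $Q$ depends on $y$ only, so the new actions are a diffeomorphic function of the actions of the gate.

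The hypersurface $Z$ of this pendulum is parametrized by $\tilde J$ and by the resonant values of $p$. Its normal direction is
$$\big(1,\ \nabla g(p),\ \tilde P'(\tilde J)\big).$$
So its Gauss map is a local diffeomorphism wherever $T'\ne0$.

Let $K$ be the arc of critical actions of the gate with resonant value $p'$, along which $J$ goes from its value at $z'$ to $J_*$. Let $K^*$ be the part of $K$ where $y<0$ and $T'\neq0$.

The point $z'$ spreads by passing over the saddle at $\xi=0.9$. By the choice of $P$, these passages do not meet the box of $\mathcal G_1$. Points of $\mathcal G_2$ above $K^*$ spread through the trapped side, and those passages stay in $|\xi|<0.1$. The ejector is not met, since $p$ stays near $p'$.

By Lemma 4.1, $U$ contains a point $z''\in\mathcal G_2$ with $y=0$ whose $G$-orbit lies slightly above the separatrix. We choose it so that this orbit crosses $\{V=0\}$ at some $p''\in(p_*,p^1)$.

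**Third step: along the boundary of the core.** Put on $\{x=0\}$, near $y=0$, a gate $\mathcal G_3$ with a small cube centered where $\xi=1/2$. Let $K$ be the part of $\{\hat I_0+g(p)=0\}$ above $[p'',p^1]\cup\overline{B_0}$, and let $K^*=K$.

On the side $Q<0$, one turn of $x$ acts as the flow of $\hat G$ during the time $T(Q)$, followed by a fixed translation. So Lemmas 4.2 and 4.4 apply as in the first step, both to $z''$ and to the points of the gate.

These passages lie in the $x$-projection of the box of $\mathcal G_2$ only at their beginning and at their end. At those moments either $\xi$ is within $0.2$ of $1/2$, or the orbit has just left $\mathcal G_2$ and $0\le\xi<0.1$. So they avoid that box, and they do not hit $\mathcal G_3$ early. The other boxes lie near $P=0$.

Lemma 4.1 concludes the proof, since $Q=0$, and hence $y=0$, above $K$. ∎

## 8. Filling the channel

**Proposition 8.1.** *After a last small perturbation, $\operatorname{vol}\mathcal D\ge c_0/m$, where $c_0>0$ does not depend on $\varepsilon$.*

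*Proof.* Let $\mathbf T=(\mathbb R/m\mathbb Z)\times\mathbb T^{n-2}$ be the torus of the angles $(t,\hat\varphi)$.

**1. Choice of the constants.** By Proposition 7.1 and compactness, there are $r_0>0$ and a compact set $\mathcal A\subset U\cap\{x=y=0\}$ which contains, above each $p\in\overline{B_0}$, a ball of $\mathbf T$ of radius $r_0$. Let $\pi_*$ be half the normalized volume of such a ball. We make the following choices, in this order.

- An integer $\ell$ with $(1-\pi_*)^\ell<1/6$, and then $\delta>0$ with $30\ell\delta<1/6$.
- A ball $B^+\supset\overline{B_0}$, of radius less than $3b_0/2$, with $|B^+\setminus B_0|\le\delta|B^+|$.
- A multiple $T_*$ of $m$ and a set $B_1\subset B_0$ with $|B_0\setminus B_1|\le\delta|B_0|$, having the following property. For $p\in B_1$, every orbit segment of length $T_*$ of the vector field $(1,\nabla g(p))$ spends at least the fraction $\pi_*$ of its time in every ball of radius $r_0$. This is possible because that flow is uniquely ergodic for almost every $p$.
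- A partition of $(0,y_0)$ into $N$ equal *cells*. Let $\pi_N$ be the supremum, over $s\in\mathbb R$ and over the cells, of the probability that $s+\delta y_0\sin2\pi t$ lies in the cell when $t$ is uniform. We have $\pi_N\to0$, and we take $(2\ell+1)^2\pi_N<1/6$.

A small parameter $\sigma>0$ will be chosen last.

**2. The stream.** For $p\in B^+$ and $y$ near $[0,y_0]$, replace $Q$ by
$$Q_\sigma=y\,(\mu a(x)+\sigma),\qquad\text{and set}\qquad s=Q_\sigma/\sigma .$$
The *stream* is the set where $0<s<y_0$ and $p\in B^+$. Away from the box of $\mathcal G_3$, the passage between two $x$-sections of the stream preserves $(s,p)$ and translates the angles along $(1,\nabla g(p))$.

Let $\mathcal T_1$ and $\mathcal T_2$ be the parts of the stream above $[0.1,0.4]$ and $[0.6,0.9]$. In these two *tubes*, $y=s$ and $\dot x=\sigma$. We make two modifications.

*The mixer.* On $\{x=1/2\}$ put a kick of amplitude $\sigma\delta y_0$, generated near the stream by $\cos(2\pi t)/2\pi$. It acts by
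$$s\mapsto s-\delta y_0\sin2\pi t,$$
and leaves $t$, $\hat\varphi$ and $p$ unchanged.

*The delays.* For each cell $c$, choose a smooth function $\Theta_c$ with compact support in $c$, such that $\Theta_c'=1$ on a subinterval of relative length $1-\delta$. Call this subinterval the *core* of $c$. Given parameters $d=(d_{i,c})\in[0,T_*]^{2N}$, replace the relation $y=s$ in $\mathcal T_i$ by
$$y=s+\sigma\,b_i(x)\chi(p)\sum_cd_{i,c}\Theta_c(s).$$
Here $b_i$ has integral $1$ and is supported inside the $x$-interval of $\mathcal T_i$, and $\chi$ is supported in $B^+$ and equals $1$ on $B_0$.

We solve this relation for $s(x,y,p)$ and use $\sigma s$ in place of $Q_\sigma$. Orbits still cross $\mathcal T_i$ with constant $(s,p)$, in time $0.3/\sigma+O(1)$. If $p\in B_0$ and $s$ lies in the core of $c$, this time is exactly $0.3/\sigma+d_{i,c}$.

The total perturbation is $O(\sigma)$ in $C^\kappa$, uniformly in $d$. On $\{x=0\}$ the stream satisfies $y=O(\sigma)$. So by (P), for $\sigma$ small and for all $d$:

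**(H)** On $\{x=0\}$, above every $(s,p)\in(0,y_0)\times B_0$, the set $U$ contains a ball of $\mathbf T$ of radius $r_0$.

**3. The return map.** Let $Y$ be the union of the exit faces of the two tubes. It consists of two copies of $\mathbf T\times(0,y_0)\times B^+$, with flux measure $\sigma\,dt\,d\hat\varphi\,ds\,dp$.

Follow the orbits *backward* in time. The first return map to $Y$ is defined almost everywhere, preserves the flux, and has the form
$$\mathcal F_d=\mathcal S\circ\mathcal P_d .$$
The map $\mathcal P_d$ is the backward passage through a tube. At a given point it depends only on the delay of that point's tube and cell. The map $\mathcal S$ goes from the entrance faces to the next exit face. We have almost no information on $\mathcal S$, but *it does not depend on $d$*.

Choose $z_0\in Y$ and $d$ independently and uniformly, and set $z_j=\mathcal F_d^{\,j}(z_0)$. For each value of $d$, each $z_j$ is uniformly distributed.

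Call a point *good* if $p\in B_1$, $s$ lies in a core, and $\delta y_0<s<(1-\delta)y_0$. The proportion of bad points is at most $5\delta$.

A good point of $\mathcal T_2$ goes through the mixer to $\mathcal T_1$. By invariance of the measure, the transitions $\mathcal T_1\to\mathcal T_1$ and $\mathcal T_2\to\mathcal T_2$ have the same probability, which is at most $5\delta/2$. Therefore, outside an event $\mathcal E_1$ of probability at most $30\ell\delta$, the points $z_0,\dots,z_{2\ell}$ are good and the two tubes alternate.

**4. Collisions.** A *collision* is a pair of indices $i<j\le2\ell$ for which $z_i$ and $z_j$ lie in the same tube and the same cell. Let $\mathcal E_2$ be the event that a collision occurs. We claim that
$$\mathbb P(\mathcal E_2\setminus\mathcal E_1)\le(2\ell+1)^2\pi_N .$$

Consider a collision with $j-i$ minimal. By stationarity, it suffices to bound by $\pi_N$ the probability of the following event: the points $z_0,\dots,z_j$ are good, the tubes alternate, and $(0,j)$ is the only collision among these points.

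Suppose first that the collision is in $\mathcal T_1$. Then $z_{j-1}$ lies in a cell of $\mathcal T_2$ which $z_0,\dots,z_{j-2}$ have not visited. Conditionally on $z_0$ and on the delays used by those points, the delay of this cell is uniform in $[0,T_*]$. Hence the angle $t$ at the mixer is uniform. The conditional probability that $z_j$ falls in the cell of $z_0$ is at most $\pi_N$.

Suppose now that the collision is in $\mathcal T_2$. We read the same orbit segment in the other direction, starting from $\mathcal P_d(z_j)$. This point is also uniform and independent of $d$. Together with the delays of the cells of $z_j,\dots,z_2$, it determines $\mathcal P_d(z_1)$.

The cell of $z_1$ in $\mathcal T_1$ is new in this exploration, so the angle $t$ at the mixer between $z_1$ and $z_0$ is conditionally uniform. The probability that $z_0$ falls in the cell of $z_j$ is again at most $\pi_N$.

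The two cases concern the two halves of $Y$, so the claim follows.

**5. Meeting $U$.** Reveal the points $z_0,z_1,\dots$ in turn. Suppose that $z_j$ is a good point of $\mathcal T_1$ in a cell not visited before. Its delay is then conditionally uniform. Its backward orbit reaches $\{x=0\}$ at a point which is uniformly distributed on an orbit segment of length $T_*$ of $(1,\nabla g(p))$. By (H) and the choice of $B_1$, this point lies in $U$ with conditional probability at least $\pi_*$.

Outside $\mathcal E_1\cup\mathcal E_2$ there are at least $\ell$ such visits. So the orbit of $z_0$ fails to meet $U$ with probability at most
$$(1-\pi_*)^\ell+30\ell\delta+(2\ell+1)^2\pi_N<\tfrac12 .$$
By Fubini's theorem, there is a value of $d$ for which at least half of $Y$ lies in $\mathcal D$. We fix this value.

**6. The volume.** Half of $Y$ has flux at least $\sigma my_0|B_0|$. The orbit segments which end at these points and lie in the tubes are pairwise disjoint, and they are contained in $\mathcal D$. For small $\sigma$, each of them lasts at least $0.2/\sigma$ in the time $\theta_0$.

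The time $\theta_0$ differs from the Hamiltonian time by the factor $\lambda$, which is bounded independently of $\varepsilon$. By (5.2),
$$\operatorname{vol}\mathcal D\ \ge\ \frac{0.2\,my_0|B_0|}{\max\lambda}\ =\ \frac{0.2\,\pi^2X_0^2|B_0|}{\max\lambda}\cdot\frac1m .\qquad∎$$

## 9. End of the proofs

**1. Theorem I.** For each small $\varepsilon$, we added finitely many small perturbations to $H_0$. We take their total $C^\kappa$ norm less than $\eta\varepsilon$. Since $1/m\ge b\sqrt\varepsilon/2$, Proposition 8.1 gives the required inequality, and the symplectic conjugacy of Section 5 preserves the measure.

A compact subset of $\mathcal D(H,\mathcal O)$ has a neighborhood whose orbits still meet every $O_i$ when $H$ is slightly changed in $C^2$. The level and its measure vary continuously. Hence $H\mapsto\operatorname{vol}\mathcal D(H,\mathcal O)$ is lower semicontinuous, which proves the last assertion. ∎

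**2. Theorem II.** Let $\mathcal O_j$ be a finite family of balls of radius $1/(4j)$ whose centers form a $1/(4j)$-dense subset of $\mathbb T^n\times h^{-1}(e)$. There is $\delta_j>0$ such that, when $\|H-h\|_{C^2}<\delta_j$, every orbit in $\mathcal D(H,\mathcal O_j)$ is $1/j$-dense in its level.

Let $\mathcal U_j$ be the set of those $f\in C^\kappa$ for which some $\varepsilon\in(0,1/j)$ satisfies
$$\varepsilon\|f\|_{C^2}<\delta_j,\qquad \operatorname{vol}\mathcal D(h+\varepsilon f,\mathcal O_j)>\varpi(\varepsilon)\sqrt\varepsilon .$$
This set is open by lower semicontinuity. It is dense by Theorem I, because $\varpi(\varepsilon)<c$ for small $\varepsilon$. For $\kappa=\infty$, apply Theorem I with each finite norm. The residual set is $\bigcap_j\mathcal U_j$. ∎

**3. The Corollary.** Apply Theorem II with $\varpi(\varepsilon)=1/|\log\varepsilon|$. For large $j$, an orbit which is $1/j$-dense meets every member of a given family $\mathcal O$. So the lower limit is at most $1/2$. The opposite inequality follows from the Appendix. ∎

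# Appendix. The KAM upper bound

We use the following form of the KAM theorem, which goes back to Lazutkin, Neishtadt and Pöschel [Po], and is proved in this regularity by Bounemoura [Bou].

*Let $\kappa>2n$, and let $K_0$ be a smooth integrable Hamiltonian whose gradient is a diffeomorphism on a ball. If $\|K-K_0\|_{C^\kappa}=O(\varepsilon)$, then above any smaller ball all points outside a set of measure $O(\sqrt\varepsilon)$ lie on invariant tori of $K$. These tori are uniformly close to tori $\{r=\mathrm{const}\}$ as $\varepsilon\to0$.*

To apply it on a single level, translate the actions so that $h$ reaches its minimum at $0$. Let $K$ be the function, homogeneous of degree $2$ in $r$, which equals $1$ on $\{h+\varepsilon f=e\}$. Define $K_0$ in the same way from $h$. Then $K_0$ has positive definite Hessian, and $\|K-K_0\|_{C^\kappa}=O(\varepsilon)$ on a shell around $\{K_0=1\}$. Cover a thinner shell by finitely many balls.

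Suppose that two members of $\mathcal O$ have projections in action with disjoint closures. The dilations in $r$ map orbits of $K$ to orbits of $K$, so for small $\varepsilon$ the cone over $\mathcal D(h+\varepsilon f,\mathcal O)$ is disjoint from the tori. Its intersection with the shell therefore has measure $O(\sqrt\varepsilon)$. By homogeneity,
$$\operatorname{vol}\mathcal D(h+\varepsilon f,\mathcal O)=O(\sqrt\varepsilon).$$
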